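# Fibered 3-manifolds in triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pseudo-Anosov map $\varphi$ of a surface, punctured at all its singularities, acts canonically on the $\mathbb Z$-graded topological Fukaya category of the surface. The orbit category $\mathcal F_\varphi$ is glued from one octahedron for each tetrahedron of a layered triangulation of the mapping torus. We classify these categories: two of them are Morita equivalent exactly when the mapping tori are homeomorphic and the fibers lie over the same face of the Thurston norm ball. In particular, $\mathcal F_\varphi$ determines the hyperbolic 3-manifold. The morphism spaces of $\mathcal F_\varphi$ are infinite-dimensional already in degree zero, and its objects need not be curves. The proof recovers the invariant foliations of $\varphi$ as a canonical pair of t-structures on the category of modules.

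**Contents.** Introduction. 1. Background on Fukaya categories of flat surfaces. 2. Quadrants. 3. Arcs. 4. Triangles. 5. Application: fibered faces.

## Introduction

In [DK], Dyckerhoff and Kapranov build the topological Fukaya category $\mathcal A$ of a punctured surface $S$ by placing an exact triangle on every triangle of a triangulation $\Delta$. A flip of $\Delta$ is an instance of the octahedral axiom. Hence $\mathcal A$ depends only on the surface, and mapping classes act on it. This paper concerns the next dimension, in which the octahedra themselves are glued together.

A flip can be seen as a flattened tetrahedron. If $\varphi$ is a mapping class, a sequence of flips from $\Delta$ to $\varphi\Delta$ gives a layered triangulation of the mapping torus $M_\varphi$. Place an object on each edge, an exact triangle on each face and an octahedron on each tetrahedron, and form the homotopy colimit. Each flip preserves the Morita type, so the result is the perfect hull of the orbit category:

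$$\mathcal F_\varphi=\mathcal A/\varphi,\qquad \operatorname{Hom}_{\mathcal F_\varphi}(a,b)=\bigoplus_{n\in\mathbb Z}\operatorname{Hom}_{\mathcal A}(a,\varphi^nb). \tag{0.1}$$

We ask how much of the 3-manifold this category remembers.

We take $\varphi$ to be pseudo-Anosov and *fully punctured*, meaning that all singularities of its foliations are punctures. Every pseudo-Anosov map acquires this property when its singularities are removed. The invariant foliations then give a canonical $\mathbb Z$-grading, and we use the $\mathbb Z$-graded form of $\mathcal A$ from [HKK]. Our main result, Theorem 5.1.1, is the following analogue of Mostow rigidity, valid over any field.

> *The categories $\mathcal F_\varphi$ and $\mathcal F_{\varphi'}$ are Morita equivalent if and only if there is a homeomorphism $M_\varphi\to M_{\varphi'}$ under which the classes of the oriented fibers lie over the same fibered face of the Thurston norm ball.*

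The equivalence is not required to respect any generators or other structure. So the hyperbolic manifold $M_\varphi$, and with it the volume, is a Morita invariant. The surface in general is not: if $b_1(M_\varphi)\geq2$, then surfaces of unbounded complexity give the same category.

**Example 0.2.** Let $S$ be the once-punctured torus and $\varphi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, so that $M_\varphi$ is the figure-eight knot complement. For the arc $a=b$ in the class $(1,0)$, the nonzero summands of (0.1) in degree $0$ have dimensions $1,2,4,9,22,\dots$. The cone of a sum of morphisms from different summands need not be a sum of curves.

For this reason the classification of objects, which underlies the known reconstruction theorems for surfaces [APS, Op], is not available. We proceed in three steps.

1. The two foliations divide the directions on $S$ into quadrants. Every equivalence preserves the corresponding subcategories (§2).
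2. Within one quadrant, every equivalence takes arcs to arcs once (0.1) is completed to Laurent series (§3).
3. For a triangulation with nearly parallel edges, the equivalence also takes triangles to triangles. The universal property of $\mathcal A$ assembles these into a map of fundamental groups (§4).

Our main tool is the stability condition of Haiden, Katzarkov and Kontsevich [HKK]. Its interaction with pseudo-Anosov maps was first studied in [DHKK]. The ampleness arguments of §1.3 are modelled on Polishchuk's work on real multiplication [Po], and Proposition 2.2.2 was suggested by the Bergman–Cohn theorem on eigenrings of free algebras [Co]. Categories attached to cyclically ordered sets appear in [DK, IT], and the cyclic order on the cusps of a veering triangulation in [FSS].

The closest earlier rigidity result is due to Kartal [Ka1, Ka2]. He studies mapping torus categories over a punctured torus and, under hypotheses on Hochschild cohomology, distinguishes them from the trivial one. His method deforms the category and is different from ours.

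We do not prove rigidity for the 2-periodic categories of [DK], nor for veering triangulations that are not layered. See Remark 5.2.3.

## 1. Background on Fukaya categories of flat surfaces

### 1.1. Chords and orbit categories

Fix a field $\mathbf k$. We identify a dg-category with its perfect hull. We write $\operatorname{Hom}^i$ for the cohomology of a mapping complex, and $\operatorname{Hom}=\operatorname{Hom}^0$.

Let $X$ be a closed connected oriented surface with a half-translation structure. Let $P\subset X$ be a nonempty finite set containing the cone points, and put $S=X-P$. Let $\varphi$ be an affine homeomorphism of $(X,P)$ with derivative $\pm\operatorname{diag}(\lambda^{-1},\lambda)$, $\lambda>1$. There are no horizontal or vertical saddle connections. The mapping torus $M$ of $\varphi|_S$ is hyperbolic of finite volume [Th2].

Put $\Pi=\pi_1S$ and $G=\pi_1M$. Thus $G$ consists of the lifts of the powers $\varphi^n$ to the universal cover $\tilde S$, and we call $n$ the *level* of such a lift. The set $C$ of cusps of $\tilde S$ is cyclically ordered. A *chord* is an unordered pair of distinct cusps. Since $M$ is hyperbolic, $G$ acts freely on chords.

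Let $\mathcal A$ be the topological Fukaya category of $S$, graded by the horizontal foliation. For any ideal triangulation, $\mathcal A$ is the homotopy colimit of one copy of $\operatorname{Perf}(A_2)$ for each triangle and one copy of $\operatorname{Perf}(\mathbf k)$ for each edge. This description is coherently independent of the triangulation ([DK], [HKK, §3]). A dg-functor out of $\mathcal A$ is therefore a *Postnikov system*, consisting of:

- for each triangle, a morphism, whose source, target and cone are attached to the three sides;
- for each edge, an isomorphism between the two objects attached to it.

For finite $I\subset C$, let $\mathcal E^I\simeq\operatorname{Perf}(A_{|I|-1})$ be the Fukaya category of the ideal polygon in $\tilde S$ with vertices $I$. Let $\mathcal E$ be the colimit of the $\mathcal E^I$. The group $G$ acts on $\mathcal E$. Write $\mathcal F=\mathcal F_\varphi$ for the dg orbit category (0.1), in the sense of [Ke].

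**Proposition 1.1.1.** *The categories $\mathcal A$ and $\mathcal F$ are the homotopy orbit categories $\mathcal E_{h\Pi}$ and $\mathcal E_{hG}$.*

*Proof.* Lift a triangulation to $\tilde S$. Its finite subpolygons are cofinal among the $I$, so $\mathcal E$ is glued from triangles along the dual tree. The group $\Pi$ acts freely on this tree, with quotient the dual graph in $S$. This gives $\mathcal A$. The remaining group $G/\Pi$ is generated by $\varphi$. ∎

The representation theory of $A_n$ describes $\mathcal E$. For graded chords $\alpha,\beta$, the space $\operatorname{Hom}^\bullet(\alpha,\beta)$ has dimension at most $1$. It is nonzero in exactly three cases:

- The chords coincide.
- They cross. The cone is then a sum of two chords.
- They share a cusp, and $\beta$ is reached from $\alpha$ by turning counterclockwise about it. The cone is then the third side of the triangle.

The images of graded chords in $\mathcal A$ or $\mathcal F$ are called *arcs*. Morphisms between arcs in $\mathcal F$ are given by $\bigoplus_{g\in G}\operatorname{Hom}^\bullet_{\mathcal E}(\alpha,g\beta)$. A nonzero element of a single summand is a *monomial*. According to the three cases, it is an isomorphism, a *crossing* or an *angle*. The $n$th summand of (0.1) is said to have *level* $n$.

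### 1.2. Geodesics and phases

We use the following results. They are [HKK, Theorems 4.3 and 5.1], the proof of the latter, and the usual computation of morphisms by intersection points (see also [OPS]).

**Theorem 1.2.1.**

*(a) The spaces $\operatorname{Hom}^i_{\mathcal A}(a,b)$ are finite-dimensional. Every object is uniquely a finite sum of arcs and of graded closed curves with indecomposable local systems. If $b$ is a closed curve, then $\operatorname{Hom}^\bullet(a,b)$ has finite total dimension.*

*(b) There is a stability condition $(Z,\mathcal P)$ on $\mathcal A$ whose central charge $Z$ is the holonomy. Its stable objects are the graded saddle connections and the graded nonsingular closed geodesics with irreducible local systems. We call the latter* closed geodesics.

*(c) A curve that is not homotopic to a nonsingular closed geodesic is represented by a chain of saddle connections meeting at angles $\geq\pi$. It is the twisted complex on these segments whose differential consists of these angles. Its Harder–Narasimhan truncation to an interval of phases is obtained by deleting the segments with phase outside the interval.*

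*(d) Let $s,s'$ be stable, of phases $\theta,\theta'$. A crossing $s\to s'$ has degree $\lceil\theta-\theta'\rceil$. An angle of size $\vartheta\pi$ has degree $\vartheta+\theta-\theta'$. If $s$ or $s'$ is a closed geodesic, then $\operatorname{Hom}^i(s,s')=0$ unless $0\leq\theta'+i-\theta\leq1$. If in addition the slopes differ, the total dimension is the number of crossings times the ranks of the local systems.*

There are finitely many holonomy vectors of bounded length. Hence:

$$\text{objects of bounded mass have only finitely many central charges.}\tag{1.2.2}$$

No phase lies in $\frac12\mathbb Z$. We define the *quadrants* and a heart:

$$\mathcal P_j=\mathcal P\bigl(\tfrac j2,\tfrac{j+1}2\bigr),\qquad \mathcal H=\mathcal P\bigl(-\tfrac12,\tfrac12\bigr).$$

All of these are preserved by $\varphi$. The pair $(\mathcal P_0,\mathcal P_{-1})$ is a torsion pair in $\mathcal H$, and nonzero objects of $\mathcal H$ have $\operatorname{Re}Z>0$. The map $\varphi$ moves phases in $(-\frac12,\frac12)$ away from $0$ and towards $\pm\frac12$. Every quadrant contains a closed geodesic, because the directions of closed geodesics are dense [Ma].

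**Remark 1.2.3 (Symmetries).** Rotating $X$ by a right angle and replacing $\varphi$ by $\varphi^{-1}$ shifts the numbering of the quadrants by one. It does not change $\mathcal F$, $M$ or the oriented fiber. We call this *rotation*.

Similarly, $\mathcal A^{\rm op}$ belongs to the mirror image of $X$, with phases $\frac12-\theta$ and monodromy $\varphi^{-1}$. This *duality* exchanges $\mathcal P_j$ and $\mathcal P_{-j}$ and preserves levels. Each statement below has rotated and dual forms, which we use freely.

### 1.3. Four lemmas

Let $\nu(a)$ be the number of arcs among the indecomposable summands of $a\in\mathcal A$.

**Lemma 1.3.1.** *There is an exact functor $\partial:\mathcal A\to\bigoplus_{p\in P}\operatorname{Perf}(\mathbf k[z_p^{\pm1}])$, with $\deg z_p>0$, having the following properties.*

*(a) It kills closed curves. It takes an arc to a sum of two modules of rank one, indexed by the ends. An angle induces an isomorphism between the summands it joins, and zero elsewhere. Distinct angles have linearly independent images.*

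*(b) It is bijective on $\operatorname{Hom}^i(a,b)$ for $a,b\in\mathcal P_0$ and $i\geq2$.*

*In particular, $\nu=\frac12\operatorname{rk}\partial$ is subadditive in exact triangles, and the spaces in (b) have dimension at most $4\nu(a)\nu(b)$.*

*Proof.* Turning about a cusp $c$ orders $C-\{c\}$ linearly. Grade the chords $cu$ so that the angles $cu\to cv$, $u<v$, have degree $0$. This identifies $\mathcal E$ with the perfect modules over this ordered set, with $uv$ the cone of $cu\to cv$. So the quotient of $\mathcal E$ by the chords not ending at $c$ is $\operatorname{Perf}(\mathbf k)$. Summing over $c$ and taking $\Pi$-orbits defines $\partial$. The element $z_p$ is the full turn about $p$.

For arcs, $\operatorname{Hom}^\bullet(\partial a,\partial b)$ has a basis of angles between their ends, now of arbitrary sign. For stable $a,b\in\mathcal P_0$, Theorem 1.2.1(d) shows that the cone of $\operatorname{Hom}^\bullet(a,b)\to\operatorname{Hom}^\bullet(\partial a,\partial b)$ lies in degrees $\leq0$. This property passes to extensions, which proves (b). It follows that $\partial$ is bijective in all large degrees for any two objects. So it kills closed curves, by Theorem 1.2.1(a). ∎

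**Lemma 1.3.2.** *There is a finite set of objects whose extension closure contains $\mathcal P_0$.*

*Proof.* Fix a triangulation by saddle connections. Let $s$ be another saddle connection. Foliate the strip of triangles crossed by $s$ by straight segments crossing $s$, and push $s$ along these segments to the left side of the strip. The curve stays transverse to the segments, so its phase stays within distance $2$ of the phase of $s$. Thus $s$ is an iterated extension of graded edges with phases in this range.

A closed geodesic is the cone of a map between sums of saddle connections crossing its cylinder, with phases within distance $1$ of its own. So the graded edges with phases in $[-5,5]$ suffice. ∎

**Lemma 1.3.3.** *Let $a\in\mathcal H$ and $b\in\mathcal P(0,1)$ be nonzero. As $n\to+\infty$, the dimensions of $\operatorname{Hom}^0(\varphi^{-n}a,b)$ and $\operatorname{Hom}^1(b,\varphi^{-n}a)$ tend to infinity. In all other degrees the dimensions stay bounded, and they are eventually zero if $a$ or $b$ is a closed geodesic.*

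*Proof.* By long exact sequences we may assume that $a$ and $b$ are stable. The geodesic $\varphi^{-n}a$ becomes long and nearly horizontal. The horizontal foliation is minimal, so the number of crossings with $b$ tends to infinity. For large $n$ these crossings have the stated degrees. Angles contribute at most $4$ to each degree. ∎

**Lemma 1.3.4.** *Let $\omega,b\in\mathcal P_0$, with $\omega$ a closed geodesic. Let $W_n\subset\operatorname{Hom}(\varphi^{-n}\omega,b)$ be subspaces of bounded codimension. Then finitely many elements of the $W_n$ give an epimorphism $\bigoplus_l\varphi^{-n_l}\omega\to b$ in $\mathcal H$.*

*Proof.* The image $b_1$ of such a finite sum lies in $\mathcal P_0$, and so does $b/b_1$. Hence the mass of $b_1$ is at most $\operatorname{Re}Z(b)+\operatorname{Im}Z(b)$. By (1.2.2) there is a largest such $b_1$. For large $n$, the map

$$\operatorname{Hom}(\varphi^{-n}\omega,b)\longrightarrow\operatorname{Hom}(\varphi^{-n}\omega,b/b_1)$$

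is onto by Lemma 1.3.3, and it kills $W_n$. So its target has bounded dimension. The same lemma gives $b/b_1=0$. ∎

## 2. Quadrants

### 2.1. Completion and cohomology

Choose a model of $\mathcal A$ on which $\varphi$ acts strictly. Replace the sums in (0.1), in each degree, by Laurent series whose levels are bounded below. This gives a dg-category $\widehat{\mathcal F}$ and a functor $\mathcal F\to\widehat{\mathcal F}$, which is injective on morphisms between objects of $\mathcal A$. A nonzero series has an *order*, its lowest level, and a *leading term*.

**Lemma 2.1.1.** *Let $f:a\to v$ and $g:w\to b$ be nonzero morphisms of $\widehat{\mathcal F}$, where $v,w\in\mathcal P_0$, $a\in\mathcal P(>-\frac12)$ and $b\in\mathcal P(<1)$. Then $feg\neq0$ for some $e\in\operatorname{Hom}^1_{\mathcal F}(b,a)$.*

*Proof.* We look for $e$ of a single level, so we may replace $f$ and $g$ by their leading terms and assume they lie in $\mathcal A$. Let $v_1\subset v$ be the image of $f$ for the heart $\mathcal H$. Let $w_1$ be the quotient of $w$ that is the image of $g$ for the heart $\mathcal P(0,1)$. Both are nonzero. Consider

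$$\operatorname{Hom}^1(b,\varphi^{-n}a)\longrightarrow\operatorname{Hom}^1(w_1,\varphi^{-n}v_1)\longrightarrow\operatorname{Hom}^1(w,\varphi^{-n}v).$$

The fiber of $a\to v_1$ lies in $\mathcal P(>-\frac12)$, and the cone of $w_1\to b$ lies in $\mathcal P(<1)$. So the cokernel of the first map is controlled by groups of degree $\geq2$ in Lemma 1.3.3. The kernel of the second map is controlled by groups of degree $0$. Both stay bounded as $n\to\infty$, while the middle dimension tends to infinity. ∎

Let $\mathcal U_j\subset\mathcal F$ be the closure of $\bigcup_{i\geq j}\mathcal P_i$ under extensions and summands. Define $\mathcal V_j$ in the same way, using $i\leq j$. Put $\mathcal R_j=\mathcal U_j\cap\mathcal V_j$. Every object of $\mathcal F$ lies in some $\mathcal U_j$ and in some $\mathcal V_j$. In both $\mathcal F$ and $\widehat{\mathcal F}$ we have

$$\operatorname{Hom}(\mathcal U_{j+1},\mathcal V_j)=0.$$

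An object $y$ of $\operatorname{Ind}\mathcal F$ is the same as a $\varphi$-equivariant object $y|$ of $\operatorname{Ind}\mathcal A$. For $a\in\mathcal A$ we have $a|=\bigoplus_n\varphi^na$. A bounded t-structure on $\mathcal A$ extends to $\operatorname{Ind}\mathcal A$ by Ind-completing its two halves [AGH]. For the heart $\mathcal H$, this gives a t-structure on $\operatorname{Ind}\mathcal F$ whose heart consists of the equivariant objects of $\operatorname{Ind}\mathcal H$. Let $\mathsf H$ be its zeroth cohomology functor.

**Lemma 2.1.2.**

*(a) An object $y\in\mathcal F$ lies in $\mathcal U_j$ if and only if $y|\in\operatorname{Ind}\mathcal P(>\frac j2)$. In particular, $y\in\mathcal U_{-1}$ lies in $\mathcal U_1$ if and only if $\mathsf H(y)=0$.*

*(b) Every $y\in\mathcal U_{-1}$ has a* cover, *that is, a morphism $a\to y$ with $a\in\mathcal P(>-\frac12)$ which is surjective on $\mathsf H$. If $y\in\mathcal U_0$, one can take $a\in\mathcal P(>0)$.*

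*(c) For $y\in\mathcal U_{-1}$, the object $\mathsf H(y)$ is the cokernel of a morphism of $\mathcal F$ between objects of $\mathcal H$.*

*Proof.* (a) Necessity is clear. Conversely, $y$ is the cone of an endomorphism of the object induced from $y|$. So $y\in\operatorname{Ind}\mathcal U_j$, and by compactness $y\in\mathcal U_j$.

(b) The functor $\mathsf H$ is right exact on $\mathcal U_{-1}$, so $\mathsf H(y)$ is finitely generated as an equivariant object. Write $y|$ as a filtered colimit as in (a), and take a sufficiently late term.

(c) The fiber of a cover lies in $\mathcal U_{-1}$ by (a). Take a cover of this fiber and apply $\mathsf H$. ∎

### 2.2. Finitely presented equivariant objects

The heart $\mathcal H$ is not Noetherian. In the next proof, the contraction of heights by $\varphi^{-1}$ takes the place of that property.

**Proposition 2.2.1.** *For $y\in\mathcal U_{-1}$, we have $\mathsf H(y)=\operatorname{coker}(r_0+r_1)$ for some $x_0,x_1\in\mathcal H$ and morphisms*

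$$r_0:x_1\to x_0,\qquad r_1:x_1\to\varphi x_0,$$

*where $r_0$ is a monomorphism. If $y\in\mathcal U_0$, one can take $x_0\in\mathcal P_0$.*

*Proof.* Start with a presentation $x_1\to x_0$ from Lemma 2.1.2(c), and arrange that its levels lie in $[0,d]$. Replace $x_0$ by $\bigoplus_{l=0}^d\varphi^lx_0$, and add relations identifying consecutive summands. This is Higman's linearization. It gives a presentation $r_0+r_1$ with levels $0$ and $1$ only.

Define subobjects of $x_0$ by

$$K_0=0,\qquad K_{n+1}=\varphi^{-1}r_1(r_0^{-1}K_n).$$

They increase, and each maps to zero in $\mathsf H(y)$. We claim that they stabilize.

For $x\in\mathcal H$, let $h_+(x)$ be the maximum of $\operatorname{Im}Z$ on subobjects of $x$. Let $h_-(x)$ be the maximum of $-\operatorname{Im}Z$ on quotients. The mass of $x$ is at most $\operatorname{Re}Z(x)+h_+(x)+h_-(x)$. For $x'\subset x$, additivity of $Z$ gives

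$$h_+(x/x')\leq h_+(x)+h_-(x'),\qquad h_-(x')\leq h_-(x)+h_+(x/x').$$

Now $x_1/r_0^{-1}K_n$ embeds in $x_0/K_n$, and $K_{n+1}$ is a quotient of $\varphi^{-1}(r_0^{-1}K_n)$. Since $\varphi^{-1}$ divides $\operatorname{Im}Z$ by $\lambda$, we get

$$h_+(x_0/K_{n+1})\leq h_+(x_0)+\lambda^{-1}\bigl(h_-(x_1)+h_+(x_0/K_n)\bigr).$$

So $h_+(x_0/K_n)$ is bounded. On quotients of $x_0$, the functions $\operatorname{Re}Z$ and $h_-$ are bounded as well. By (1.2.2), the $K_n$ stabilize at some $K$.

Replace $x_0$ by $x_0/K$ and $x_1$ by $x_1/r_0^{-1}K$. This gives the required presentation. We have changed $x_0$ only by translates, sums and quotients, and these preserve $\mathcal P_0$. ∎

**Proposition 2.2.2.** *Let $y\in\mathcal U_{-1}$, and suppose that the equivariant object $\mathsf H(y)$ has an infinite-dimensional endomorphism algebra. Then there are a cover $a\to y$, an object $\omega\in\mathcal P_0$ and a morphism $y\to\omega$ in $\widehat{\mathcal F}$ whose composite with the cover is nonzero.*

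*Proof.* Take a presentation as in Proposition 2.2.1, and put $Q=\operatorname{coker}r_0$.

Suppose first that $Q\neq0$. Let $\omega\in\mathcal P_0$ be a closed geodesic. The $\mathcal F$-module $\operatorname{Hom}^\bullet_{\widehat{\mathcal F}}(-,\omega)$ is coconnective for our t-structure. Therefore

$$\operatorname{Hom}_{\widehat{\mathcal F}}(y,\omega)=\ker\bigl(\operatorname{Hom}_{\widehat{\mathcal F}}(x_0,\omega)\to\operatorname{Hom}_{\widehat{\mathcal F}}(x_1,\omega)\bigr),$$

and restriction to a cover is injective on this space. By Lemma 1.3.3, there is $N$ such that $\operatorname{Hom}(Q,\varphi^n\omega)\neq0$ and $\operatorname{Hom}^1(Q,\varphi^n\omega)=0$ for $n\geq N$. Choose a nonzero $\xi_N:x_0\to\varphi^N\omega$ factoring through $Q$. Then solve $\xi_nr_0+\varphi(\xi_{n-1})r_1=0$ successively for $n>N$. The series $\sum\xi_n$ is the required morphism.

Now suppose that $Q=0$. We show that the endomorphism algebra is finite-dimensional. In this case $\mathsf H(y)$ is a telescope

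$$\operatorname{colim}\bigl(x\xrightarrow{\ \tau\ }\varphi x\xrightarrow{\ \varphi\tau\ }\varphi^2x\to\cdots\bigr).$$

For $b\in\mathcal P_{-1}$ we have $\operatorname{Hom}(b,\varphi^nb)=0$ for large $n$. So we may replace $x$ by its largest subobject in $\mathcal P_0$.

Among all such descriptions with $x\in\mathcal P_0$, choose one minimizing $\operatorname{Re}Z(x)+\operatorname{Im}Z(x)$. Then $\tau$ is an epimorphism in $\mathcal H$, since otherwise we could replace $x$ by $\varphi^{-1}(\operatorname{im}\tau)$. Its kernel $b$ lies in $\mathcal P_{-1}$, since otherwise we could divide $x$ by the $\mathcal P_0$-part of $b$. We obtain an exact triangle

$$b\to x\xrightarrow{\ \tau\ }\varphi x\xrightarrow{\ \delta\ }b[1].$$

As $\operatorname{Hom}(x,\varphi^nb)=0$, the maps $\operatorname{Hom}(x,\varphi^nx)\to\operatorname{Hom}(x,\varphi^{n+1}x)$ are injective. So an equivariant endomorphism of the telescope is represented by some $f:x\to\varphi^{n+1}x$ with

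$$\varphi(f)\,\tau=\varphi^{n+1}(\tau)\,f.$$

Put $g=\varphi^n(\delta)f$. Composing the equation with $\varphi^{n+1}(\delta)$ gives $\varphi(g)\tau=0$. So $\varphi(g)$ factors through a morphism $b[1]\to\varphi^{n+1}b[1]$. Such morphisms vanish for $n\geq n_0$, with $n_0$ independent of $f$. In that range $g=0$, and $f$ lifts to $\varphi^nx$. Hence the endomorphism algebra embeds in $\operatorname{Hom}(x,\varphi^{n_0}x)$. ∎

### 2.3. Invariance of the quadrants

Let $(X',P',\varphi')$ be a second set of data. We mark all objects attached to it by a prime.

**Theorem 2.3.1.** *Let $\Psi:\mathcal F'\to\mathcal F$ be an exact equivalence. After rotating $X'$ a suitable number of times, we have $\Psi(\mathcal U'_j)=\mathcal U_j$ and $\Psi(\mathcal V'_j)=\mathcal V_j$ for all $j$.*

*Proof.* Identify $\mathcal F'$ with $\mathcal F$. By Lemma 1.3.2, there is $N$ with $\mathcal P'_k\subset\mathcal U_{k-N}\cap\mathcal V_{k+N}$ for all $k$. So we can define integers

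$$\kappa(j)=\max\{k:\mathcal P'_k\not\subset\mathcal U_{j+1}\},\qquad \iota(j)=\min\{k:\mathcal P'_k\not\subset\mathcal V_{j-1}\}.$$

We claim that $\kappa(j)\leq\iota(j)$. By rotation it is enough to treat $j=0$. Write $\kappa=\kappa(0)$ and $\iota=\iota(0)$.

We have $\mathcal P'_\kappa=\mathcal P'_{\kappa+2}[-1]\subset\mathcal U_{-1}$. Let $\omega'\in\mathcal P'_\kappa$ be a closed geodesic. Apply Lemma 1.3.4 to $X'$ and the quadrant $\mathcal P'_\kappa$. The morphisms it produces have cones in the extension closure of $\mathcal P'_{\kappa+1}$ and $\mathcal P'_{\kappa+2}$. These cones lie in $\mathcal U_1$, so the morphisms are surjective on $\mathsf H$.

Suppose that $\operatorname{End}\mathsf H(\omega')$ were finite-dimensional. Take $b=\omega'$ in the lemma, and let $W_n$ consist of the morphisms killed by $\mathsf H$. We get $\mathsf H(\omega')=0$. Now take any $b\in\mathcal P'_\kappa$, and let $W_n$ be the whole space. We get $\mathsf H(b)=0$. So $\mathcal P'_\kappa\subset\mathcal U_1$, a contradiction.

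Proposition 2.2.2 therefore gives a nonzero composite $a\to\omega'\to v$ with $v\in\mathcal P_0$. Dually, for a closed geodesic $\omega''\in\mathcal P'_\iota$, there is a nonzero composite $w\to\omega''\to b$ with $w\in\mathcal P_0$ and $b\in\mathcal P(<1)$. The maps $a\to\omega'$ and $\omega''\to b$ belong to $\mathcal F$. By Lemma 2.1.1, some composite

$$\omega''\to b\xrightarrow{\ e\ }a[1]\to\omega'[1]$$

is nonzero in $\mathcal F$. Theorem 1.2.1(d), applied to $X'$, now gives $\kappa\leq\iota$. This proves the claim.

Thus $\mathcal P'_k\subset\mathcal U_{j+1}$ for $k>\kappa(j)$, and $\mathcal P'_k\subset\mathcal V_j$ for $k<\kappa(j+1)$. Since $\mathcal U_{j+1}\cap\mathcal V_j=0$, we get $\kappa(j+1)\leq\kappa(j)+1$. Equality holds because $\kappa(j+2)=\kappa(j)+2$.

Rotate $X'$ so that $\kappa(j)=j$. Then $\mathcal P'_j\subset\mathcal R_j$, so $\mathcal U'_j\subset\mathcal U_j$ and $\mathcal V'_j\subset\mathcal V_j$. By symmetry, $\mathcal U_j\subset\mathcal U'_{j+d}$ and $\mathcal V_j\subset\mathcal V'_{j+d}$ for some $d$. Then $\mathcal P'_0\subset\mathcal R'_d$, which forces $d=0$. ∎

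## 3. Arcs

### 3.1. Splitting off an arc

**Proposition 3.1.1.** *Every $y\in\mathcal R_0$ is the cone of a morphism $r=r_0+r_1:x_1\to x_0$ of levels $0$ and $1$, where $x_0$, $x_1$ and $Q=\operatorname{cone}(r_0)$ lie in $\mathcal P_0$. Dually, $y$ is the fiber of a morphism $x^0\to x^1$ between objects of $\mathcal P_0$. If $y\neq0$, the composite $x_0\to y\to x^0$ is nonzero in $\mathcal F$, hence in $\widehat{\mathcal F}$.*

*Proof.* We have $y=\mathsf H(y)$. Take a presentation from Proposition 2.2.1 with $x_0\in\mathcal P_0$. Replace the pair $(x_1,x_0)$ by $(\varphi x_0,T)$, where $T=\operatorname{coker}(x_1\to x_0\oplus\varphi x_0)$. The new relation is the difference of the two natural maps from $\varphi x_0$ to $T$ and to $\varphi T$.

The new $r_0$ is again a monomorphism with cokernel $Q$, and all three objects now lie in $\mathcal P_0$. Since $r_0$ is a monomorphism, so is $r$. Hence $y$ is its cone. The last assertion follows from $\operatorname{Hom}(x_1[1],y)=0$ and $\operatorname{Hom}(x_0,x^1[-1])=0$. ∎

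Let $\gamma\in\mathcal P_0$ be an arc. For an endomorphism $f$ of $\gamma$ in $\widehat{\mathcal F}$, let $\epsilon(f)\in\mathbf k$ be the class of its level $0$ term modulo the radical of $\operatorname{End}_{\mathcal A}(\gamma)$. Since $\gamma\not\simeq\varphi^n\gamma$ for $n\neq0$, the map $\epsilon$ is a ring homomorphism.

**Lemma 3.1.2.** *If $\epsilon(f)=0$, then the order of $f^n$ tends to infinity. So $\operatorname{End}_{\widehat{\mathcal F}}(\gamma)$ is local, with maximal ideal $\ker\epsilon$. Two arcs of $\mathcal P_0$ that are isomorphic in $\widehat{\mathcal F}$ differ by a power of $\varphi$.*

*Proof.* By comparison of phases, the graded algebra $B=\operatorname{End}_{\mathcal F}(\gamma)$ vanishes below some level $-n_0$. The ideal generated by $B_{\geq N}$ therefore lies in $B_{\geq N-2n_0}$. The quotient by this ideal is finite-dimensional. In it, $\ker\epsilon$ is an ideal spanned by nilpotent homogeneous elements, so it is nilpotent. This proves the first two assertions.

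If two series are inverse to each other, then two of their homogeneous terms compose to an automorphism in $\mathcal A$. This proves the last one. ∎

The next lemma lets us pass from series back to finite sums.

**Lemma 3.1.3.** *Let $y\in\mathcal R_0$, and let $\gamma\in\mathcal P_0$ be an arc which is a summand of $y$ in $\widehat{\mathcal F}$. Then there are morphisms $i:\gamma\to y$ and $p:y\to\gamma$ in $\mathcal F$ with $\epsilon(pi)=1$.*

*Proof.* We first construct $\zeta\in\operatorname{End}_{\mathcal F}(\gamma)$, of a single positive level, such that

$$L(b)=\bigoplus_{n\geq n_0}\operatorname{Hom}^1(\gamma,\varphi^nb)$$

is finitely generated over $\mathbf k[\zeta]$ for all $b\in\mathcal P_0$ and all $n_0$.

Choose $m>0$ so that $\varphi^m$ fixes every prong of the foliations. Fix a geodesic lift $\tilde\gamma$. For each cusp $c$ on it, including the endpoints, let $\ell_c$ be the lift of $\varphi^m$ fixing $c$ and its prongs. Use the description of $\mathcal E$ by the ordered set $C-\{c\}$ from the proof of Lemma 1.3.1. The element $\ell_c$ preserves the gradings of the chords $cu$. It moves each endpoint $v\neq c$ of $\tilde\gamma$ forward, because $\gamma\in\mathcal P_0$.

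The angles $cv\to c\,\ell_cv$ thus induce a morphism $\zeta_c:\tilde\gamma\to\ell_c\tilde\gamma$ of degree $0$. It is bijective on $\operatorname{Hom}^\bullet(-,cu)$ unless $u$ lies between such a $v$ and $\ell_cv$. Put $\zeta=\sum_c\zeta_c$.

Since $\mathbf k[\zeta]$ is Noetherian, it suffices to check finite generation for stable $b$. For a closed geodesic, $L(b)$ is finite-dimensional by Lemma 1.3.3.

Let $b$ be a saddle connection, and let $g\in G$ have large level. Then $g\tilde b$ is long and nearly vertical. Its crossings with the segments of $\tilde\gamma$ have degree $0$. So $\operatorname{Hom}^1(\tilde\gamma,g\tilde b)$ vanishes unless $g\tilde b$ ends at one of the cusps $c$, and this $c$ is unique.

On the part of $L(b)$ belonging to $c$, the map $\zeta_c$ is a bijection from level $n$ to level $n+m$, for large $n$. For $c_1\neq c$, the map $\zeta_{c_1}$ kills this part, because neither endpoint of $\ell_{c_1}g\tilde b$ lies on $\tilde\gamma$. Finite generation follows.

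Now let $i,p$ be morphisms of $\widehat{\mathcal F}$ with $pi=1$. Write $y=\operatorname{cone}(r)$ as in Proposition 3.1.1. For suitable $n_0$, the composite $\gamma\to y\to x_1[1]$ lies in the kernel of the $\zeta$-adic completion of $r:L(x_1)\to L(x_0)$. Completion is exact on finitely generated modules. Therefore

$$i=\sum_l i_l\,g_l(\zeta)+i_0,$$

where the sum is finite, the $i_l$ belong to $\mathcal F$, the $g_l$ are power series, and $i_0$ factors through a series $\gamma\to x_0$.

Either $\epsilon(pi_l)\neq0$ for some $l$, or $\epsilon(pi_0)\neq0$. In the second case the same holds for a finite truncation of the series. So we may take $i$ in $\mathcal F$. The dual argument then replaces $p$, and we rescale. ∎

**Proposition 3.1.4.** *Let $y\in\mathcal R_0$, and suppose that $\operatorname{Hom}^q_{\mathcal F}(y,y)$ is infinite-dimensional for some $q\geq3$. Then some arc of $\mathcal P_0$ is a summand of $y$ in $\widehat{\mathcal F}$.*

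*Proof.* Write $y=\operatorname{cone}(r)$ as above. Define the *windows*

$$y_{[m,n]}=\operatorname{coker}\Bigl(\bigoplus_{l=m}^n\varphi^lx_1\to\bigoplus_{l=m}^n\varphi^lx_0\Bigr)\in\mathcal P_0,$$

where the last component $\varphi^n(r_1)$ is omitted. A window is filtered by the subobjects $y_{[l,n]}$, with subquotients $\varphi^lQ$.

Let $I\subset(0,\frac12)$ be a compact interval. The Harder–Narasimhan truncation of $y_{[m,n]}$ to $I$ is independent of $m\ll0\ll n$. Call it $y_I$. We have $\varphi y_I=y_{\varphi I}$.

*Step 1: the numbers $\nu(y_I)$ are unbounded.* Choose $\theta$ and $d$ so that the phases of $Q$ lie in $(\varphi^{-d}\theta,\varphi^d\theta)$. For a long window, put $I=[\varphi^{m+d}\theta,\varphi^{n-d}\theta]$. The truncation of $y_{[m,n]}$ to $I$ is $y_I$. The parts above and below $I$ are translates of two fixed objects.

If the $\nu(y_I)$ were bounded, the $\nu(y_{[m,n]})$ would therefore be bounded too. Now $y|$ is a filtered colimit of extensions of $y_{[m,n]}$ by $\varphi^{n+1}x_0$. By Lemma 1.3.1, $\operatorname{Hom}^q_{\mathcal F}(a,y)$ would be finite-dimensional for $a\in\mathcal P_0$ and $q\geq2$. Taking $a=x_0$ and $a=x_1$ contradicts the hypothesis.

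*Step 2: some arc is a summand of $y_J$ for arbitrarily large $J$.* Let $I\subset J$. By Theorem 1.2.1(c), $y_I$ is obtained from $y_J$ by deleting segments. For a saddle connection $s$ with phase $\theta_s\in I$, let $e_I(s)$ count the ends of arc summands of $y_I$ whose terminal segment is $s$. Then $e_J(s)\leq e_I(s)$. The number of arcs of $y_I$ that are proper pieces of curves of $y_J$ is at most

$$\sum_{\theta_s\in I}\bigl(e_I(s)-e_J(s)\bigr).$$

Up to powers of $\varphi$, only finitely many $s$ occur as segments. So there is $d_1$ such that $e_I(s)$ takes its minimal value as soon as $I\supset[\varphi^{-d_1}\theta_s,\varphi^{d_1}\theta_s]$. Only segments within $d_1$ periods of an endpoint of $I$ contribute to the sum. Hence the sum is at most a constant $N$, independent of $I$ and $J$.

Choose $I$ with $\nu(y_I)>N$. For every $J\supset I$, some arc of $y_I$ is then a summand of $y_J$. One arc $\gamma$ has this property for arbitrarily large $J$.

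*Step 3: passage to the limit.* By the definition of $\widehat{\mathcal F}$,

$$\operatorname{Hom}_{\widehat{\mathcal F}}(\gamma,y)=\operatorname*{colim}_m\lim_n\operatorname{Hom}(\gamma,y_{[m,n]}),\qquad \operatorname{Hom}_{\widehat{\mathcal F}}(y,\gamma)=\operatorname*{colim}_n\lim_m\operatorname{Hom}(y_{[m,n]},\gamma).$$

The level $0$ term of a composite is computed in any large window. The filtrations by windows and by phases are cofinal in each other, so we may use the $y_J$ instead.

The phases of $\gamma$ lie in $I$. Hence the pairing $\epsilon(pi)$ on $\operatorname{Hom}(\gamma,y_J)\times\operatorname{Hom}(y_J,\gamma)$ factors through the corresponding spaces for $y_I$. These spaces are finite-dimensional. So the images in them stabilize as $J$ grows, and the stable images lift to the limits. By Step 2, the pairing is nonzero on the stable images. Lemma 3.1.2 finishes the proof. ∎

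Every arc $\gamma\in\mathcal P_0$ satisfies the hypothesis of this proposition. Indeed, at an end $c$ we can compose a fixed positive number of full turns with any power of $\zeta_c$. This gives infinitely many angles of the same degree.

### 3.2. Matching the arcs

From now on we identify $\mathcal F'$ with $\mathcal F$ by an equivalence, normalized as in Theorem 2.3.1. Thus $\mathcal R'_j=\mathcal R_j$. We do not assume any relation between the two completions $\widehat{\mathcal F}$ and $\widehat{\mathcal F}{}'$.

**Lemma 3.2.1.** *Let $\gamma\in\mathcal P_0$ and $\gamma'\in\mathcal P'_0$ be arcs. Let $i:\gamma'\to\gamma$ and $p:\gamma\to\gamma'$ be morphisms of $\mathcal F$ with $\epsilon'(pi)=1$. Then $i$ and $p$ are invertible in $\widehat{\mathcal F}$.*

*Proof.* Write $pi=1-u$, and let $\omega'\in\mathcal P'_0$ be a closed geodesic. Lemmas 3.1.2 and 1.3.3, applied to $X'$, give:

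(i) For every $e\in\operatorname{Hom}^1_{\mathcal F}(\gamma',\omega')$, we have $eu^N=0$ for large $N$.

Apply Proposition 3.1.1 for $X$ to the objects $\omega'$ and $\gamma'$ of $\mathcal R_0$. For $\omega'$ it gives a nonzero composite $a\to\omega'\xrightarrow{\xi}v$ with $a,v\in\mathcal P_0$. For $\gamma'$ it gives a morphism $\gamma'\to x^0$ that is injective on $\operatorname{Hom}_{\widehat{\mathcal F}}(w,-)$ for all $w\in\mathcal P_0$. Lemma 2.1.1 then gives:

(ii) For every nonzero $f:w\to\gamma'$ in $\widehat{\mathcal F}$ with $w\in\mathcal P_0$, there is $e$ as in (i) with $\xi ef\neq0$.

A nonzero $f$ exists by Proposition 3.1.1. Take the corresponding $e$. By (i), the element $pi$ acts invertibly on the span of the $eu^l$, $0\leq l<N$. So for every $n$, the series $\xi ef$ is a linear combination of the series

$$(\xi eu^lp)\,(ip)^n\,(if),\qquad 0\leq l<N.$$

If $\epsilon(ip)=0$, their orders tend to infinity with $n$, which is impossible. So $ip$ is invertible in $\widehat{\mathcal F}$. We get $\gamma'\simeq\gamma\oplus d$ in $\widehat{\mathcal F}$, with $i$ vanishing on $d$.

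Any $f:w\to d$ satisfies $f=uf$, so $f=0$ by (i) and (ii). Write $\gamma'=\operatorname{cone}(x_1\to x_0)$. The projection $\gamma'\to d$ vanishes on $x_0$, so it factors through $x_1[1]$. But $\operatorname{Hom}_{\widehat{\mathcal F}}(x_1[1],\gamma')=0$. Hence $d=0$. ∎

**Theorem 3.2.2.**

*(a) For every arc $\gamma\in\mathcal P_0$, there are an arc $\gamma'\in\mathcal P'_0$ and morphisms $\gamma'\rightleftarrows\gamma$ in $\mathcal F$ that are invertible in $\widehat{\mathcal F}$. Under $\gamma'\simeq\gamma$, the elements of $\operatorname{End}_{\mathcal F}(\gamma')$ killed by $\epsilon'$ are killed by $\epsilon$.*

*(b) Every arc of $\mathcal P'_0$ is isomorphic in $\widehat{\mathcal F}$ to an arc of $\mathcal P_0$.*

*(c) Two arcs of $\mathcal P'_0$ that are isomorphic in $\widehat{\mathcal F}$ differ by a power of $\varphi'$.*

*Proof.* (a) Apply Proposition 3.1.4 and Lemma 3.1.3 to $X'$ and $y=\gamma$. Then apply Lemma 3.2.1. If $\epsilon'(u)=0$, that lemma also applies to $i(1-tu)$ for every $t\in\mathbf k$. So all $1-tu$ are invertible in $\widehat{\mathcal F}$, which forces $\epsilon(u)=0$.

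Lemmas 3.1.3 and 3.2.1 show that arcs $\gamma$ and $\gamma'$ which are isomorphic in $\widehat{\mathcal F}{}'$ are isomorphic in $\widehat{\mathcal F}$. The converse holds by symmetry. So (b) follows from (a) with $X$ and $X'$ exchanged, and (c) follows from (b) and Lemma 3.1.2 for $X'$. ∎

## 4. Triangles

We now assume that $\mathcal F'\simeq\mathcal F$ is a Morita equivalence of dg-categories.

### 4.1. Lattices

Define $\widehat{\mathcal F}{}^+$ in the same way as $\widehat{\mathcal F}$, using only levels $\geq0$. There are dg-functors

$$\widehat{\mathcal F}\longleftarrow\widehat{\mathcal F}{}^+\longrightarrow\mathcal A,$$

the second of which takes the level $0$ term. A *lattice* of $b\in\widehat{\mathcal F}$ is a lift of $b$ to $\widehat{\mathcal F}{}^+$. Its image $b_0\in\mathcal A$ is the *special fiber*.

For $a\in\mathcal A$, a lattice gives a complete exhaustive filtration on the mapping complex from $a$ to $b$. Its graded pieces are the mapping complexes from $a$ to $\varphi^lb_0$, $l\in\mathbb Z$. If some page of the resulting spectral sequence vanishes in degree $q$, then $\operatorname{Hom}^q_{\widehat{\mathcal F}}(a,b)=0$. The same holds for morphisms from $b$ to $a$.

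**Lemma 4.1.1.** *Let $b\in\mathcal A'$ be a nonzero sum of arcs. Suppose that $b$ has a lattice in $\widehat{\mathcal F}$ with special fiber $b_0\in\mathcal P_0$. Then $b\in\mathcal P'_0$ and $\nu(b_0)>0$. If $b_0$ is a saddle connection, then the lattice is isomorphic to $b_0$, and $b$ is a single arc.*

*Proof.* Let $b_k\to b$, with $0\neq b_k\in\mathcal P'_k\subset\mathcal R_k$, be the highest piece of the filtration of $b$ by the quadrants of $X'$. The rotated form of Proposition 3.1.1 gives $w\in\mathcal P_k$ and a morphism $w\to b_k$ that is nonzero in $\widehat{\mathcal F}$. It remains nonzero in $b$, since the fiber of $b_k\to b$ lies in $\mathcal V_{k-1}$. The lattice then forces $k\leq0$. Dually, the lowest piece has index $\geq0$. So $b\in\mathcal P'_0$.

By Theorem 3.2.2(b), some arc $\gamma\in\mathcal P_0$ is a summand of $b$ in $\widehat{\mathcal F}$. Therefore

$$\operatorname{Hom}^q_{\widehat{\mathcal F}}(\gamma,b)\neq0\quad\text{for arbitrarily large }q.\tag{4.1.2}$$

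By Lemma 1.3.1 and the spectral sequence, $\nu(b_0)>0$.

Let $b_0=s$ be a saddle connection. We try to lift $\operatorname{id}_s$, level by level, to a morphism from $s$ to the lattice. Suppose that this first fails at level $n$, with obstruction $0\neq e\in\operatorname{Hom}^1(s,\varphi^ns)$. By Theorem 1.2.1(d), $e$ is a combination of angles. So $\partial e\neq0$.

In large degrees, the first nonzero differential of the spectral sequence is then composition with $\partial e$. It has square zero. Since $\partial s$ has rank $2$, the map $\partial e$ has rank $1$, and the differential is exact. This contradicts (4.1.2).

So lifts exist to all levels. By finite-dimensionality they can be chosen compatibly, and their limit is an isomorphism. Finally, $s$ is indecomposable in $\widehat{\mathcal F}$, and each summand of $b$ is nonzero there. So $b$ is a single arc. ∎

### 4.2. The developing map

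**Lemma 4.2.1.** *There is a triangulation $\Delta$ of $(X,P)$ by saddle connections whose phases lie in an interval $I\subset(0,\frac12)$ with $I\cap\varphi I=\emptyset$.*

*Proof.* Choose a direction $\theta\in(0,\frac12)$ without saddle connections. Contract the metric in this direction by a factor $T$, and take a Delaunay triangulation [MS]. In the original metric, each triangle is inscribed in an immersed ellipse with no point of $P$ in its interior. The ratio of its axes is $T$, and its long axis has direction $\theta$.

The foliation in direction $\theta$ is minimal. So strips in this direction that have a given width and avoid $P$ have bounded length. Hence the short axes tend to $0$ as $T\to\infty$. The lengths of saddle connections are bounded below, so the directions of all edges tend to $\theta$. ∎

Grade the edges of $\Delta$ so that their phases lie in $I$. Then every degree $0$ morphism between edges in $\widehat{\mathcal F}$ has order $\geq0$. In particular, every automorphism of an edge lifts to $\widehat{\mathcal F}{}^+$, and its leading term is a scalar.

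**Theorem 4.2.2.** *There are an injective homomorphism $\rho:G\to G'$ and a $\rho$-equivariant injection $j:C\to C'$ that preserves the cyclic order.*

*Proof.* For each edge $s$ of $\Delta$, choose an arc $s'\in\mathcal P'_0$ and an isomorphism $s'\simeq s$ in $\widehat{\mathcal F}$, as in Theorem 3.2.2(a).

*Step 1: triangles go to triangles.* A triangle $t$ of $\Delta$ gives an exact triangle

$$s_1\xrightarrow{\ m_t\ }s_2\to s_3\to s_1[1]$$

of edges with increasing phases, whose three maps are angles. The edges do not cross, and all angles $s_1\to s_2$ of degree $0$ have the same size. So $\operatorname{Hom}_{\mathcal A}(s_1,s_2)$ is spanned by $m_t$ and at most one other angle $\bar m_t$, which joins the two remaining ends.

Suppose that $\bar m_t$ exists. Together with the other two angles of $t$, it forms an angle $\pi$ between the two ends of $s_3$. So for nonzero scalars $\mu$ and $\bar\mu$, the cone of $\mu m_t+\bar\mu\bar m_t$ is a closed geodesic parallel to $s_3$.

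The composite $s'_1\to s_1\to s_2\to s'_2$ belongs to $\mathcal F$. It is therefore a finite sum of monomials for $X'$. Viewed as a series from $s_1$ to $s_2$, at least one of these monomials has a level $0$ term $\mu m_t+\bar\mu\bar m_t$ with $\mu\neq0$. Call it $m'_t$.

By Lemma 3.1.2, $m'_t$ is not invertible. So its cone is a sum of one or two arcs of $\mathcal A'$. This cone has a lattice with special fiber $\operatorname{cone}(\mu m_t+\bar\mu\bar m_t)$. Lemma 4.1.1 shows that $\bar\mu=0$, that the lattice is isomorphic to $s_3$, and that the cone is a single arc of $\mathcal P'_0$. By Theorem 3.2.2(c), this arc is a translate of $s'_3$. Hence $m'_t$ is an angle of an ideal triangle in $\tilde S'$ whose sides represent $s'_1,s'_2,s'_3$.

*Step 2: the triangles fit together.* These triangles, glued by monomial isomorphisms, form a Postnikov system. It defines a dg-functor $\Phi:\mathcal A\to\mathcal F'$.

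The system lifts to $\widehat{\mathcal F}{}^+$. Indeed, each $m'_t$ lifts, the cone of the lift is $s_3$, and all automorphisms of edges lift. The special fiber $\Phi_0:\mathcal A\to\mathcal A$ of the lifted functor is the tautological Postnikov system, up to nonzero scalars.

Suppose that the two triangles adjacent to an edge $s$ were sent to the same side of $s'$. Let $z$ be the full turn about an endpoint of $s$, written as a product of angles of triangles. Two consecutive factors of $\Phi(z^2)$ would then be angles at different ends of $s'$. So $\partial'$ would kill $\Phi(z^2)$, and $\Phi(z)$ would be nilpotent by Lemma 1.3.1(b). But the leading term of $\Phi(z)$ in $\widehat{\mathcal F}$ is a nonzero multiple of $z$, which is not nilpotent.

Thus adjacent triangles go to opposite sides. Developing along the dual tree of the lifted triangulation, we obtain an injection $j:C\to C'$ that preserves the cyclic order. It is equivariant for a homomorphism $\Pi\to G'$.

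The functor $\Phi$ lifts to a functor $\mathcal E\to\mathcal E'$. On every finite subpolygon, this lift is an equivalence onto the category of the image polygon. It takes each chord $uv$ to the chord $j(u)j(v)$, and angles to angles. For the same reason, $\Phi_0$ fixes all arcs, and fixes all angles up to nonzero scalars.

*Step 3: compatibility with the monodromy.* Let $s$ be an edge. The arc $\Phi(\varphi s)$ has a lattice with special fiber $\varphi s$. By Lemma 4.1.1, it lies in $\mathcal P'_0$ and its lattice is isomorphic to $\varphi s$. Since $\varphi s\simeq s$ in $\mathcal F$, Theorem 3.2.2(c) shows that $\Phi(\varphi s)$ is a translate of $s'$.

So $m''_t=\Phi(\varphi m_t)$ is an angle from $s'_1$ to $s'_2$. Like $m'_t$, it has order $0$, and its leading term is a nonzero multiple of $m_t$. We claim that $m''_t$ and $m'_t$ are proportional.

Write the full turn about the vertex of $m_t$ as $z=z_1m_t$. The product $\Phi(z_1)m''_t$ has a nonzero multiple of $z$ as its leading term, so it is not nilpotent. As in Step 2, this forces $m''_t$ to join the same ends as $m'_t$.

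Hence one of the two is the other composed with an endomorphism $u$ of $s'_2$, which is either a scalar or an angle. An angle is killed by $\epsilon'$. By Theorem 3.2.2(a) it is killed by $\epsilon$, so it has positive order as an endomorphism of $s_2$. Both $m'_t$ and $m''_t$ have order $0$, so $u$ is a scalar. This proves the claim.

Let $\tilde\varphi\in G$ be a lift of $\varphi$. By the claim, for each lifted triangle there is $g\in G'$ such that $j\tilde\varphi=gj$ on its three vertices. The group $G'$ acts freely on chords, so adjacent triangles give the same $g$. Hence $j\tilde\varphi=gj$ on all of $C$.

Since $\Pi$ and $\tilde\varphi$ generate $G$, every $h\in G$ satisfies $jh=\rho(h)j$ for a unique $\rho(h)\in G'$. This defines a homomorphism $\rho$. It is injective because $j$ is. ∎

## 5. Application: fibered faces

### 5.1. The classification theorem

We regard $M$ as a compact manifold with torus boundary. Let $\|\cdot\|$ be the Thurston norm on $H_2(M,\partial M;\mathbb R)$.

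By [Th1], the class of an oriented fiber $S$ has norm $-\chi(S)$. It lies in the open cone over a top-dimensional face of the unit ball, which we call its *fibered cone*. By Fried's theorem [Fr], every primitive integral class in this cone is represented by a cross-section of the suspension flow of $\varphi$. The return map is pseudo-Anosov, and its foliations are cut out by the suspensions of the foliations of $\varphi$.

**Theorem 5.1.1.** *Let $\varphi$ and $\varphi'$ be fully punctured pseudo-Anosov maps of oriented surfaces $S$ and $S'$, with mapping tori $M$ and $M'$. The following are equivalent.*

*(a) The dg-categories $\mathcal F_\varphi$ and $\mathcal F_{\varphi'}$ are Morita equivalent.*

*(b) There is a homeomorphism $h:M\to M'$ such that $h_*[S]$ and $[S']$ lie in the same fibered cone.*

*Proof.* (b)$\Rightarrow$(a). Identify $M$ with $M'$. By Fried's theorem, we may take $S'$ to be a cross-section of the suspension flow of $\varphi$, with return map $\varphi'^{\pm1}$. After a rotation of $X'$, the sign is $+$.

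Projection along the flow in $\tilde M$ gives a $G$-equivariant homeomorphism $\tilde S'\to\tilde S$. It preserves the orientation, the cusps and the horizontal foliation, and hence the gradings of chords. So $\mathcal E'\simeq\mathcal E$ equivariantly, and Proposition 1.1.1 applies.

(a)$\Rightarrow$(b). Take $\rho$ and $j$ from Theorem 4.2.2. The Kleinian group $\rho(G)$ is isomorphic to $G$. A compact core of its quotient manifold has Euler characteristic $0$, so its boundary consists of tori. Hence $\rho(G)$ is a lattice. By Mostow–Prasad rigidity,

$$\operatorname{vol}M=[G':\rho(G)]\operatorname{vol}M'.$$

Exchanging the roles of $M$ and $M'$ shows that the index is $1$. So $\rho$ is induced by an isometry $h:M\to M'$. By equivariance, $j$ is the induced bijection of cusps.

It remains to compare the cones. The cyclic order gives a $G$-invariant cocycle on triples of cusps, with values $\pm1$ and $0$. Summing it over the triangles of an ideally triangulated surface defines a linear functional $o$ on $H_2(M,\partial M;\mathbb R)$.

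A fiber $\Sigma$ has an ideal triangulation with $2\|[\Sigma]\|$ triangles. So $o\leq2\|\cdot\|$ on the fibered cone of $[S]$, with equality at $[S]$. The norm is linear on this open cone, so $o=2\|\cdot\|$ on all of it.

The same holds for $o'$ and $[S']$. Since $j$ preserves the cyclic order, $o'\circ h_*=o$. Two top-dimensional faces with the same supporting functional coincide, which proves (b). ∎

### 5.2. Consequences

**Corollary 5.2.1.** *The Morita class of $\mathcal F_\varphi$ determines the hyperbolic manifold $M$ up to isometry.*

*(a) If $b_1(M)=1$, then $\mathcal F_{\varphi'}\simeq\mathcal F_\varphi$ if and only if $\varphi'$ is conjugate to $\varphi$ or $\varphi^{-1}$ by an orientation-preserving homeomorphism.*

*(b) If $b_1(M)\geq2$, then $\mathcal F_\varphi$ arises from surfaces of arbitrarily large complexity $|\chi|$.*

*Proof.* In case (a), the fibered cone contains a single primitive class, and its fiber is unique up to isotopy. In case (b), it contains primitive classes of arbitrarily large norm. ∎

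Agol [Ag] attaches to $\varphi$ a canonical layered triangulation of $M$, called its *veering triangulation*. Its triangles are oriented by the fiber. It depends only on the fibered cone [MT], and the surfaces it carries span the closure of that cone [LMT]. So Theorem 5.1.1 has the following combinatorial form.

**Corollary 5.2.2.** *The categories $\mathcal F_\varphi$ and $\mathcal F_{\varphi'}$ are Morita equivalent if and only if the veering triangulations of $\varphi$ and $\varphi'$ are isomorphic by a map preserving the orientations of the triangles.* ∎

**Remark 5.2.3.** The proof of (b)$\Rightarrow$(a) also applies to the 2-periodic categories of [DK]. Our proof of the converse does not, because it uses t-structures. It also uses the fibration, through the levels and the estimate in Proposition 2.2.1. We leave open whether the converse holds in the 2-periodic setting, and whether Corollary 5.2.2 extends to veering triangulations that are not layered.
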